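\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Op}{\mathcal{O}p}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Int}{\operatorname{int}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Loose isocontact embeddings in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that codimension-two isocontact embeddings have a flexible class in every ambient dimension at least five. One local modification, which changes neither the formal class nor the induced contact structure, makes any two formally isotopic embeddings contact isotopic. This upgrades the existence h-principle of Casals, Pancholi and Presas to a classification, also in parametric form, and yields a Whitney trick that disjoins the modified embeddings from arbitrary closed sets.
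\end{abstract}
\maketitle

\section{Introduction}

This article proves a uniqueness h-principle for codimension-two isocontact embeddings.

Casals, Pancholi and Presas \cite{CPP} showed that a smoothly standard codimension-two contact disk can be disjoined from a smoothly standard Legendrian sphere. From this Legendrian Whitney trick they deduced that every formal isocontact embedding of codimension two is formally isotopic to a genuine one. The genuine representative is not unique \cite{CaEt}. For contact structures and for Legendrians, uniqueness is restored by passing to the overtwisted \cite{BEM,El} and loose \cite{Mu} classes. We construct the corresponding class of contact embeddings.

Throughout, $n\geq2$, $(M,\xi)$ is a cooriented contact manifold of dimension $2n+1$, and $(N,\xi_N)$ is a compact connected one of dimension $2n-1$. A \emph{formal isocontact embedding} is an embedding $f:N\to M$ with a homotopy of monomorphisms from $df$ to one that pulls back $\xi$, with its coorientation and conformal symplectic structure, to $\xi_N$. If $\dd N\neq\emptyset$, embeddings are proper, and they are genuine and fixed near $\dd N$. Isotopy through isocontact embeddings, or through contact submanifolds, is denoted by $\simeq$. Such isotopies extend to ambient contact isotopies.

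Let $\iota:\R^{2n-1}\to\R^{2n+1}$ be the linear inclusion of standard contact spaces. An \emph{isocontact long knot} is an isocontact embedding $X:\R^{2n-1}\to\R^{2n+1}$ equal to $\iota$ outside a compact set. Isotopies of long knots are compactly supported, and $X$ is \emph{formally trivial} if it is formally isotopic to $\iota$. Shrinking $X$ by a contact dilation and inserting it in a Darboux chart of the pair $(M,f(N))$ defines the connected sum $f\#X$. Such charts form a connected space and can be moved past each other, so this operation is well defined and commutative up to isotopy. Our main result is the following.

\begin{theorem}[Loose isocontact embeddings]\label{thm:main}
For each $n\geq2$ there is a formally trivial isocontact long knot $\LL$ such that, for all $N$ and $M$, any two formally isotopic isocontact embeddings $f_0,f_1:N\to M$ satisfy
$$f_0\#\LL\simeq f_1\#\LL.$$
Call an isocontact embedding \emph{loose} if it is isotopic to one of the form $f\#\LL$. Then every formal isotopy class of formal isocontact embeddings $N\to M$ contains exactly one isotopy class of loose embeddings.
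\end{theorem}

Both $N$ and $M$ may be tight, and the normal bundle is arbitrary. The knot $\LL$ is unique up to isotopy: if $\LL'$ has the same property, then $\LL\simeq\LL\#\LL'\simeq\LL'$. There is also a version for families.

\begin{theorem}\label{thm:par}
Let $f_t:N\to M$, $t\in D^m$, be formal isocontact embeddings which are genuine for $t\in\dd D^m$. Suppose that in a fixed Darboux ball of $M$ they are genuine, independent of $t$, and given by $\LL$, with its knotted part inside the ball. Then the family is homotopic, relative to $\dd D^m$, to a family of isocontact embeddings.
\end{theorem}

For loose embeddings, the Whitney trick \cite[Theorem 1]{CPP} extends from a standard Legendrian sphere in a ball to any obstacle in any manifold.

\begin{theorem}[Whitney trick for closed sets]\label{thm:whitney}
Let $f:N\to M$ be loose and let $A\subseteq M$ be closed. If a smooth isotopy disjoins $f$ from $A$, then so does an isotopy of isocontact embeddings. Without looseness this fails, already for the standard disk in the standard ball.
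\end{theorem}

Existence results in codimension two are also due to Honda and Huang \cite{HH}, Lazarev \cite{La}, and Pancholi and Pandit \cite{PP}. Uniqueness was known for open $N$ and in codimension at least four \cite{EM,Gr}. Cardona and Presas \cite{CaPr} proved it for embeddings with overtwisted complement, a hypothesis that excludes tight $M$. It fails in general \cite{Av,CaEt,CF}; see \cite{Et} for a survey. The closest construction to ours is Avdek's stabilization \cite{Av}, which also preserves the formal class and the induced structure, and which he uses to produce non-isotopic embeddings. We do not decide whether his stabilizations are loose, and our $\LL$ is not explicit.

The strategy of reducing to universal holes, arranged along a covering by translates, comes from \cite{BEM}. Our holes play a role similar to that of the plugs in \cite{EP,HH}. We use the existence theorem of \cite{CPP} and do not reprove it.

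The hypothesis $n\geq2$ enters in Steps 2 and 3 of Subsection \ref{ssec:proof} and in the cited h-principles. For transverse knots, the analogous result is the stable equivalence theorem of Fuchs and Tabachnikov \cite{FT}. There, each stabilization changes the formal class and the number needed depends on the knots.

{\bf Organization.} Section \ref{sec:holes} constructs families of contact submanifolds by filling copies of a single hole. Section \ref{sec:iso} corrects their induced contact structure and proves Theorems \ref{thm:main}--\ref{thm:whitney}. We write $\Op(C)$ for an unspecified neighborhood of $C$, and $kX$ for the connected sum of $k$ copies of $X$.

\section{The universal hole}\label{sec:holes}

A codimension-two submanifold inside a hypersurface is contact exactly when it is transverse to the characteristic foliation. We will approximate a submanifold that fails this condition by a sawtooth, and break each drop of the sawtooth into copies of one model. When the drops occur in a Legendrian direction, these copies can be rescaled to have as much room around them as we like. One filling of the model then serves for all of them.

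Besides Gray stability and the standard neighborhood theorems with parameters \cite{Ge}, we use the following results.

\begin{itemize}
\item[(H1)] (Gromov; \cite[Theorem 10.3.2]{EM}.) Consider a family of almost contact structures on a vector bundle of positive rank over $N$, parametrized by a ball. Suppose it is genuine over $\Op(\dd N)$ and for boundary parameters. Then, near the zero section and relative to these sets, it is homotopic to a family of contact structures.

\item[(H2)] (Directed embeddings; \cite[2.4.5]{Gr}, \cite[Section 19.4]{EM}, see also \cite{RS}.) Let $f_t:N\to U$, $t\in\La$, be a compact family of codimension-two embeddings, let $W\subseteq N\times\La$ be open, and let $V_{t,s}$, $s\in[0,1]$, be nowhere zero vector fields on $U$. Suppose $V_{t,0}$ is nowhere tangent to $f_t$ over $W$, and $V_{t,s}\circ f_t$ is independent of $s$ off a compact subset of $W$. Then there is a $C^0$-small isotopy $f_{t,s}$ of $f_t$, compactly supported in $W$, with $V_{t,s}$ nowhere tangent to $f_{t,s}$ over $W$.

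\item[(H3)] (\cite{BEM,El}.) An almost contact structure on a disk that is genuine near the boundary is homotopic, relative to the boundary, to an overtwisted contact structure. The latter is unique up to isotopy relative to the boundary.

\item[(H4)] (Murphy \cite{Mu}; \cite[Chapter 7]{CE}.) In ambient dimension at least five, a proper formal Legendrian embedding that is genuine off a compact set is formally isotopic to a loose one. The latter is unique up to Legendrian isotopy. Isotopies are compactly supported, and each component is required to be loose in the complement of the others.

\item[(H5)] (\cite[Theorems 2 and 8]{CPP}.) A formal isocontact embedding $N\to M$ is formally isotopic to a genuine one. This holds relative to $\dd N$, because Gromov's theorem for the complement of a Darboux ball holds relative to $\dd N$ \cite[Theorem 2.3]{CaPr}, and \cite[Theorem 8]{CPP} applies in a tubular neighborhood of the remaining disk.
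\end{itemize}

\subsection{Construction of the hole}

Give $\R^{2n+1}$ the coordinates $(v,q,p,b,a)$ and the contact form
$$\alpha_{st}=\alpha'+p\,dq-a\,db,$$
where $\alpha'$ is the standard left-invariant contact form on the Heisenberg group $\R^{2n-3}\ni v$. Write $y=(v,q)$ and regard it as a point of the product group $\G=\R^{2n-3}\times\R$. Left translations of $\G$ and translations in $b$ preserve $\alpha_{st}$. The \emph{graph} of a function $P(y,b)$ is $\{a=0,\ p=P(y,b)\}$. On it,
$$\alpha_{st}\wedge d\alpha_{st}^{\,n-1}=(n-1)\,P_b\;\alpha'\wedge(d\alpha')^{n-2}\wedge db\wedge dq.$$
We orient graphs so that they are positive contact submanifolds exactly where $P_b>0$.

Given a function $\sigma(y)$, let $\varphi_q$ be the contact isotopy of $\R^{2n-3}$ with $\varphi_0=\mathrm{id}$ and Hamiltonian $-\sigma(\cdot,q)$. Write $\varphi_q^*\alpha'=e^{h}\alpha'$, with $h=h(y)$, and put
$$\Phi_\sigma(y)=(\varphi_q(v),q),\qquad
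T_\sigma(y,p,b,a)=\big(\Phi_\sigma(y),\ \sigma(\Phi_\sigma(y))+e^hp,\ b,\ e^ha\big).$$
Then $T_\sigma^*\alpha_{st}=e^h\alpha_{st}$, and $T_\sigma$ takes the graph of $P$ to the graph of $\sigma+(e^hP)\circ\Phi_\sigma^{-1}$.

We now fix data that depend only on $n$. Choose a left-invariant metric on $\G$, with balls $B(r)$ about the origin, and a maximal $1$-separated set $\Gamma\subseteq\G$. Choose a closed Euclidean ball $\Omega_0$ about the origin and $R>0$ with $\overline{B(2)}\subseteq\Int\Omega_0$ and $\Omega_0\subseteq B(R-1)$. Each ball of radius $2R$ contains a bounded number of points of $\Gamma$. Hence we can color $\Gamma$ with colors $1,\dots,c$ so that points of the same color are more than $2R$ apart. Let $\kappa:\G\to[0,1]$ be supported in $\Int\Omega_0$ and equal to $1$ on $B(2)$. Let $\varrho:\R\to[0,1]$ equal $0$ for $b\leq-1/4$ and $1$ for $b\geq1/4$. A small constant $\eta=\eta(n)\in(0,1)$ is chosen in the proof of Lemma \ref{lem:slab}, and we set $\theta=\eta/(20c+4)$. Define
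$$Q=\Omega_0\times\{|p|\leq2,\ |b|\leq1,\ |a|\leq1\},$$
$$H_\tau=\text{graph of }\ \theta b-\tau\eta\,\kappa(y)\varrho(b)\ \text{ in }Q,\qquad\tau\in[0,1].$$
The \emph{hole} is $H_1$. The disk $H_0$ lies in a linear contact subspace, so $(Q,H_0)$ is a Darboux chart for a contact pair. For $\e\leq1$ it is mapped into itself by the contact dilation $d_\e$, which multiplies the central coordinate of $v$ by $\e^2$ and all other coordinates by $\e$.

In what follows $\La$ is a compact convex body containing $0$ in a Euclidean space. A \emph{parameter ball} is the intersection of $\La$ with a closed round ball centered in $\La$. Interiors and boundaries in the parameter directions are taken relative to $\La$. Given contact forms $\alpha_t$ on a manifold $U^{2n+1}$ and embeddings $f_t:N\to U$, $t\in\La$, a point of $N\times\La$ is \emph{bad} if $f_t^*\alpha_t$ is not a positive contact form there. The bad set is compact.

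\begin{proposition}[Reduction to holes]\label{prop:holes}
Suppose that there are no bad points over $t=0$ or on $\dd N$, and that the Reeb field of $\alpha_t$ is not tangent to $f_t(N)$ at any bad point. After an isotopy of the family $f_t$, fixed for $t=0$ and near $\dd N$, there are smooth families of contact embeddings $\psi_{j,t}:Q\to(U,\ker\alpha_t)$ and functions $\tau_j:\La\to[0,1]$, $j=1,\dots,k$, such that $\tau_j(0)=0$ and, for every $t\in\La$:
\begin{enumerate}
\item the images of the $\psi_{j,t}$ are disjoint and contain all bad points;
\item $\psi_{j,t}^{-1}(f_t(N))=H_{\tau_j(t)}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:holes}}\label{ssec:proof}

We first confine the bad points to regions of the following kind. A \emph{shallow slab} consists of a parameter ball $\La'\not\ni0$, a compact box $\Omega\subseteq\G$, an interval $J=[b_-,b_+]$, and contact charts of $(U,\ker\alpha_t)$, $t\in\La'$, with domain
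$$\{y\in\Omega,\ |p|\leq p_0,\ b\in J,\ |a|\leq a_0\},$$
in which $f_t(N)$ is the graph of a function $P(y,b,t)$. We require a compact set $E\subseteq\Int(\Omega\times\La')$ and a number $0<\nu<\eta p_0/16$ such that:
\begin{itemize}
\item[(a)] $P(y,b_-,t)=0$, and $P_b>0$ unless $(y,t)\in\Int E$ and $b\in\Int J$;
\item[(b)] $G(y,t):=P(y,b_+,t)$ satisfies $G>-\nu$ on $E$ and $G>\nu$ on $\dd E$.
\end{itemize}

\begin{lemma}\label{lem:slab}
In a shallow slab, let $\La''\subseteq\Int\La'$ be a concentric parameter ball with $E\subseteq\Omega\times\Int\La''$. Then $P$ can be changed on a compact subset of $\Int(\Omega\times J\times\La')$ so that all bad points of the slab lie in disjoint charts $\psi_{j,t}$, $t\in\La''$. These charts are contained in the slab and satisfy Proposition \ref{prop:holes}(2), with each $\tau_j$ compactly supported in $\Int\La''$.
\end{lemma}

We postpone the proof of Lemma \ref{lem:slab} to the end of this subsection.

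\smallskip\noindent{\bf Step 1: Flow boxes.}
Let $W\subseteq\Int N\times(\La\setminus\{0\})$ be the open set where the Reeb field is not tangent to $f_t(N)$. Put $\beta_t=f_t^*\alpha_t$ and define $Z_t$ by $i_{Z_t}\mathrm{vol}=d\beta_t^{\,n-1}$. On $W$ the form $d\beta_t$ has maximal rank, so $Z_t\neq0$. A point is bad if and only if $\beta_t(Z_t)\leq0$. If $u$ is supported in a fixed compact subset of $W$ and is $C^0$-small, pushing $f_t$ along the Reeb flow for time $u$ gives embeddings that induce $\beta_t+du$.

Choose $g\geq0$, compactly supported in $W$, with $\beta_t(Z_t)+g>0$. Let $T_0>0$ be small, and consider the forward $Z_t$-trajectories of duration $T_0$ that start in $\operatorname{supp}g$. We claim that there are finitely many pairwise disjoint closed $(2n-2)$-disks $D_i\subseteq N$ and parameter balls $\La_i$, with $D_i\times\La_i\subseteq W$, such that:
\begin{itemize}
\item[-] $D_i$ lies in a level set of a local function $b$ with $Z_tb>0$ near $D_i$ for $t\in\La_i$;
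\item[-] each of these trajectories crosses some $\Int D_i$ at an interior time, with $t\in\Int\La_i$.
\end{itemize}
This is a parametric form of Wilson's blocking disks \cite{Wi}. To prove it, cover $\operatorname{supp}g$ by finitely many compact sets, on each of which one local function $b$ increases along initial arcs of the trajectories. The diameters of these arcs have a positive lower bound, and we use only disks of smaller diameter. Treat the compact sets in turn. An arc is connected, so it is not contained in the union of the disjoint disks already chosen. It therefore crosses a small disk, in a level set of $b$, that misses them. By compactness finitely many new disks suffice, and moving them slightly to distinct levels makes them disjoint. This proves the claim.

Thicken the $D_i$ to disjoint balls $B_i\subseteq N$. Write $g=\sum g_l$, where each $g_l\geq0$ is supported in a thin flow tube leading to some $\Int D_i\times\Int\La_i$. Integrate $Z_tu_l=g_l$ along the tube, starting from zero, and cut $u_l$ off inside $B_i$. Then $|\sum u_l|\leq3T_0\max g$, so for small $T_0$ we may push by $\sum u_l$. Afterwards all bad points lie in the interiors of the sets $B_i\times\La_i$.

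Since $B_i$ and $\La_i$ can be taken small, Darboux's theorem completes $b$ to coordinates $(x,b)\in\C^{n-1}\times\R$ on $B_i$, depending on $t\in\La_i$, in which the induced form is $\lambda+du$ for a function $u(x,b,t)$. Here $\lambda=\frac12\omega(x,dx)$ and $\omega$ is the standard symplectic form. The Reeb flow sweeps out a hypersurface with induced form $dz+\lambda$. By the neighborhood theorem for hypersurfaces, there are ambient coordinates in which the contact structure is $\ker(dz+\lambda-a\,db)$ and
$$f_t(N)=\{a=0,\ z=u(x,b,t)\}.$$
The bad points are those with $u_b\leq0$. We treat each $B_i$ separately, by compactly supported $C^0$-small changes. The hypersurfaces $\{z=u(\cdot,b,t)\}$ of $Y=(\R^{2n-1},dz+\lambda)$ will be called \emph{slices}.

\smallskip\noindent{\bf Step 2: Twisting.}
We use a Nash twist to make the slices transverse to the contact structure of $Y$ at all bad points. Choose a compactly supported $r(x,b,t)$ with $u_b+r^2/2>0$. For large $\ell$, put $w=\ell^{-1/2}r\cdot(e^{i\ell b},0,\dots,0)\in\C^{n-1}$ and consider the map
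$$(x,b)\longmapsto\big(x+w,\ b,\ z=u-\tfrac12\omega(x,w)\big).$$
For fixed $b$, the map $x\mapsto x+w$ is $C^1$-close to the identity. So the image is the graph of a function $u'$, which is $C^0$-close to $u$ and equal to it off a compact set. The image of $\dd_b$ is a tangent vector on which $db=1$ and
$$dz+\lambda=u_b-\tfrac12\omega(x,w_b)+\tfrac12\omega(x+w,w_b)=u_b+\tfrac12r^2>0.$$
On the graph of $u'$ we have $dz+\lambda=(d_xu'+\lambda)+u'_b\,db$. Hence $u'_b>0$ wherever $d_xu'+\lambda=0$, as desired. Rename $u'$ as $u$.

\smallskip\noindent{\bf Step 3: Shallow slabs.}
Let $(x_0,b_0,t_0)$ be bad. By Step 2, near the corresponding point $Y$ has a Darboux chart $(y,p)$, with form $\alpha'+p\,dq$, in which the slice is $\{p=0\}$ and $\dd p/\dd z>0$. A nearby slice is a graph $p=\sigma(y)$ with $\sigma$ $C^\infty$-small. Composing with $T_\sigma$ gives an \emph{adapted chart}, in which that slice is $\{p=0\}$. Each such chart extends to an ambient one by keeping $b$ and multiplying $a$ by the conformal factor.

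Choose a box $\Omega$, numbers $p_0,w_0>0$, an interval $I$ about $b_0$, a parameter ball $\La'\subseteq\La_i$ about $t_0$, and a round ball $O$ about $(x_0,t_0)$ with the following properties. For $(b,t)\in I\times\La'$ the adapted chart is defined on $\Omega\times[-p_0,p_0]$, where it satisfies $w_0<\dd p/\dd z<2w_0$. For $b\in I$, the parts of the slices over $\overline O$ correspond to a subset of $\Int(\Omega\times\La')$. These properties persist under $C^\infty$-small changes of the slices.

Cover the bad set by finitely many, say $m_0$, of the open half-size sets $\frac12O\times\frac12I$. For each of them choose a compactly supported $\chi:I\to[0,1]$ equal to $1$ on $\frac12I$. Choose also $m$ compactly supported functions $g:O\to[-2,1]$, equal to $1$ on $\frac12O$, whose negative sets are pairwise disjoint thin shells. We arrange that each $g$ equals $-2$ on the boundary of a concentric closed ball $E$, and that the closure of $\{g>0\}$ lies in $\Int E$. Enumerate all the resulting triples as $(\chi_j,g_j,E_j)$, and set
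$$A=\frac{1+\max|u_b|}{m},\qquad e=u_b+A\sum_j\chi_j(b)g_j(x,t).$$
The negative terms of the sum contribute at least $-2m_0A$. Thus $e\geq1-2m_0A$ on the half-size sets. Outside them, $u_b$ has a positive lower bound. Fix $m$ so large that $e>0$ everywhere.

Choose disjoint closed intervals $J_j\subseteq\R/\Z$ of a common length $d$. Choose functions $S_j:\R/\Z\to\R$ with $S_j'\leq1$, and with $S_j'=1$ off a compact subset of $\Int J_j$. For a new large $\ell$, replace $u$ by
$$\tilde u=u+\frac A\ell\sum_j\chi_j(b)\,g_j(x,t)\,S_j(\ell b).$$
This changes the slices by $O(1/\ell)$ in every $C^r$-norm in $(x,t)$, and
$$\tilde u_b=e-A\sum_j\chi_jg_j\,\big(1-S_j'(\ell b)\big)+O(1/\ell).$$
So at a bad point there is a $j$ with $\ell b\in\Int J_j$, $\chi_j>0$ and $g_j>0$.

Let $J=[b_-,b_+]$ be a component of $\{\ell b\in J_j\}$ that meets $\operatorname{supp}\chi_j$. Over $J$, use the charts adapted to the slices of $\tilde u$ at $b_-$, and let $E$ correspond to $E_j$. Condition (a) holds for large $\ell$, since $P_b$ and $\tilde u_b$ have the same sign and the slices move by only $O(1/\ell)$ over $J$. Evaluating $e$ and $\chi_j$ at $b_-$, we have
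$$\tilde u|_{b_+}-\tilde u|_{b_-}=\frac{d\cdot e-A\chi_jg_j}{\ell}+O(\ell^{-2}),\qquad
G=\frac{\dd p}{\dd z}\cdot\big(\tilde u|_{b_+}-\tilde u|_{b_-}\big)+O(\ell^{-2}).$$
Since $g_j\leq1$ everywhere and $g_j=-2$ on $\dd E_j$, condition (b) holds for large $\ell$ with
$$\nu=\frac{2w_0}{\ell}\Big(A\chi_j(b_-)+\frac d4\min e\Big).$$
Moreover $\nu=O(1/\ell)$, so $\nu<\eta p_0/16$. All bad points now lie in finitely many disjoint shallow slabs.

\smallskip\noindent{\bf Step 4: Extension to all parameters.}
Apply Lemma \ref{lem:slab} in each slab. It remains to extend its charts from $\La''$ to $\La$. Let $x_j(t)\in N$ be the point corresponding to $y=0$, $b=0$ in the chart $\psi_{j,t}$. It lies in $B_i\cap\{b\in\Int J\}$. These subsets of $N$ are independent of $t$, and they are disjoint for different slabs.

Choose a concentric parameter ball $\La'''\subseteq\Int\La''$ whose interior contains the supports of the $\tau_j$, and a smooth map $\rho:\La\to\La''$ equal to the identity near $\La'''$. For $t$ outside these supports, $B_i\cap\{b\in J\}$ has no bad points, and $\psi_{j,t}$, where defined, is a Darboux chart of the pair $(U,f_t(N))$. Precompose it with $d_{\e(t)}$, where $\e=1$ on the supports and $\e$ is tiny near $\dd\La'''$. The complement of $\Int\La'''$ retracts radially onto $\dd\La'''$. Hence the parametric Darboux theorem extends these charts over $\La$, as tiny Darboux charts centered at the distinct points $f_t(x_j(\rho(t)))$. Extend $\tau_j$ by zero. This proves Proposition \ref{prop:holes}.\hfill$\Box$

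\medskip\noindent{\bf Proof of Lemma \ref{lem:slab}.}
By (b), there is a function $\tau:\Omega\times\La'\to[0,1]$ supported in $\Int E$ and equal to $1$ on $E\cap\{G\leq\nu\}$. By (a), $G>0$ off $\Int E$. So there is a function $\e:\Omega\times\La'\to(0,1]$ with $\e=1$ on $E$ and $\nu\e<G$ off $E$. Then $G>\nu(\e-2\tau)$ everywhere.

Change coordinates by
$$(v,q,p,b,a)\longmapsto\Big(d_\delta v,\ \frac{\delta^2q}{\mu},\ \mu p,\ b_-+\mu'b,\ \frac{\delta^2a}{\mu'}\Big),\qquad
\mu=\frac{4\nu}{\eta},\quad\mu'=\frac{b_+-b_-}{4c+4}.$$
This multiplies $\alpha_{st}$ by $\delta^2$ and acts on $\G$ by an automorphism. In the new coordinates $J=[0,4c+4]$, and for small $\delta$ the slab includes $|p|\leq4$ and $|a|\leq1$. Furthermore,
\begin{equation}\label{eq:margin}
G>\tfrac\eta4(\e-2\tau),
\end{equation}
with a positive margin independent of $\delta$. Every left-invariant $y$-derivative of $\e$ and $\tau$ of positive order tends uniformly to zero as $\delta\to0$.

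Before rescaling, fix a compact neighborhood in $\Int\Omega$ of the projection of $E$. Let $\Gamma'$ be the set of points of $\Gamma$ in its rescaled image. For small $\delta$, the balls $\gamma B(R)$, $\gamma\in\Gamma'$, lie in $\Int\Omega$. Suppressing $t$, define recursively
$$\sigma_1=3\theta\e,\qquad
\sigma_{i+1}=\sigma_i+5\theta\e-\eta\sum_{\gamma\in\Gamma'\text{ of color }i}\tau(\gamma)\,\kappa_\gamma.$$
Here, for $\gamma$ of color $i$, we apply the construction of $T_\sigma$ to $\sigma(y)=\sigma_i(\gamma y)$ and follow it by left translation by $\gamma$. We call the resulting maps $T_\gamma$ and $\Phi_\gamma$, and the conformal factor $e^{h_\gamma}$. Then $\kappa_\gamma=(e^{h_\gamma}\kappa)\circ\Phi_\gamma^{-1}$, extended by zero.

If $\sigma_i$ is $C^2$-small, then
\begin{equation}\label{eq:close}
\gamma\overline{B(1)}\subseteq\Phi_\gamma(B(2)),\qquad\Phi_\gamma(\Omega_0)\subseteq\gamma B(R),\qquad\tfrac12<e^{h_\gamma}<\tfrac32\ \text{ on }\Omega_0.
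\end{equation}
In that case the $\kappa_\gamma$ of color $i$ have disjoint supports, and their $C^r$-norms are bounded in terms of the $C^{r+2}$-norm of $\sigma_i$. All norms are left-invariant. For small $\delta$ the $C^{2c+2}$-norm of $\e$ is at most $2$. By induction on $i$, for small $\eta$ the $C^{2(c+2-i)}$-norm of $\sigma_i$ is at most $C\eta$, where $C$ depends only on $n$. We fix $\eta=\eta(n)$ so small that this induction goes through, \eqref{eq:close} holds at every stage, and $|\sigma_i|<1$. This choice does not depend on the slab.

For $t\in\La''$ and $\gamma\in\Gamma'$ of color $i$, let $\psi_\gamma:Q\to U$ be $T_\gamma\circ d_{\e(\gamma)}$ followed by the translation $b\mapsto b+4i$. These charts lie in the slab. Their projections to $(y,b)$-space, which we call \emph{footprints}, are disjoint. Note that $\e(\gamma)=1$ whenever $\tau(\gamma)\neq0$. Hence $\psi_\gamma(H_{\tau(\gamma)})$ is the graph, over the footprint, of
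\begin{equation}\label{eq:prescribed}
\sigma_i+\theta\,(e^{h_\gamma}\circ\Phi_\gamma^{-1})\,(b-4i)-\eta\,\tau(\gamma)\kappa_\gamma\,\varrho(b-4i),\qquad|b-4i|\leq\e(\gamma).
\end{equation}
We must extend these functions so that the $b$-derivative is positive off the footprints.

Put $m_i=\sigma_i-\frac52\theta\e$, so that $m_1>0$. A line $\{y\}\times J$ meets at most one footprint of color $i$. If it meets none, then $m_{i+1}(y)>m_i(y)$. If it meets that of $\gamma$, then $\frac32\e(\gamma)<\frac52\e(y)$ for small $\delta$, so \eqref{eq:prescribed} starts above $m_i(y)$ and ends below $m_{i+1}(y)$. Every $y$ with $\tau(y)\neq0$ is within distance $1$ of some $\gamma\in\Gamma'$, and $\kappa_\gamma(y)>1/2$ by \eqref{eq:close}. Therefore, as $\delta\to0$,
$$m_{c+1}\leq(5c+1)\theta\e-\tfrac\eta2\tau+o(1)=\tfrac\eta4(\e-2\tau)+o(1).$$
By \eqref{eq:margin}, $m_{c+1}<G$ for small $\delta$.

Thus, along each line, the prescribed values increase across every gap between consecutive footprints, and across the gaps at the ends of $J$. Near each $(y,t)$ we can therefore find a function that equals \eqref{eq:prescribed} near the footprints, equals the old $P$ near $\dd J$, and has positive $b$-derivative off the footprints. For $y$ near $\dd\Omega$, and for $t\notin\La''$, we take the old $P$. These conditions are convex, so a partition of unity in $(y,t)$ produces the new $P$. The required functions are $\tau_\gamma(t)=\tau(\gamma,t)$.\hfill$\Box$

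\subsection{Filling the holes}

A \emph{long knot} is a contact submanifold of $\R^{2n+1}$ that is the image of a smooth embedding equal to $\iota$ off a compact set. Its induced contact structure is arbitrary. It is \emph{unknotted} if it is smoothly isotopic, as a submanifold, to $\iota(\R^{2n-1})$.

\begin{lemma}\label{lem:fill}
There is a smooth family of contact submanifolds $F_\tau\subseteq Q$, $\tau\in[0,1]$, equal to $H_\tau$ near $\dd Q$. The long knot $K_0$ defined by $F_0$ in the Darboux chart $(Q,H_0)$ is unknotted. Its induced structure is homotopic to the standard one through almost contact structures, relative to infinity.
\end{lemma}

\begin{proof}
Consider a graph with $P_b>0$ near its boundary. In the differential of $(y,b)\mapsto(y,P,b,0)$, deform the entry $P_b$ linearly to a positive function, relative to the boundary. This is a homotopy of monomorphisms, and its endpoint pulls $(\alpha_{st},d\alpha_{st})$ back to an almost contact structure. The choices involved are convex.

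Apply (H3) and then (H5) to $H_1\cap\{|b|\leq1/2\}$ inside $Q\cap\{|b|\leq1/2\}$. This isotopes it, relative to the boundary, to a contact disk $F$ in the given almost contact class. Let $F_\tau$ be $H_0$ for $b\leq-1/2$ and $F$ for $|b|\leq1/2$. For $b\geq1/2$, let it be the graph of
$$\theta b-\eta\kappa+(1-\tau)\eta\kappa\,\tilde\varrho(b),$$
where $\tilde\varrho$ is nondecreasing, $0$ near $b=1/2$ and $1$ near $b=1$. This is a contact submanifold equal to $H_\tau$ near $\dd Q$. For the last two claims, undo the isotopy and deform the resulting graph linearly to $H_0$.
\end{proof}

\begin{proposition}\label{prop:family}
Let $\xi_t$, $t\in\La$, be contact structures on $U^{2n+1}$. Let $N\subseteq U$ be a contact submanifold for $\xi_0$, and suppose $\xi_t=\xi_0$ near $\dd N$. Then there are $k\geq0$ and a smooth family of contact submanifolds $N_t\subseteq(U,\xi_t)$, equal to $N$ near $\dd N$, with $N_0\simeq N\#kK_0$.
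\end{proposition}

\begin{proof}
Choose contact forms $\alpha_t$ that are independent of $t$ near $\dd N$. Choose a small relatively compact neighborhood $U_0$ of $N$. Take finitely many functions $\chi_l\geq0$, each supported in an open ball in $\Int U$, with $\sum\chi_l\leq1$. We require equality near the closure of the set of points of $\overline U_0$ where $\alpha_t$ depends on $t$.

For $\vartheta:U\to[0,1]$, let $\alpha_{\vartheta t}$ be the form whose value at a point $o$ is that of $\alpha_{\vartheta(o)t}$. Raise $\vartheta$ from $0$ to $\sum\chi_l$ by linearly adding the functions $\chi_l/m$, one at a time and in cyclic order. Wherever $\alpha_t$ depends on $t$ in $\overline U_0$, we have $d\vartheta=O(1/m)$. So for large $m$ all these forms are contact on $U_0$. We have joined the constant family $\alpha_0$ to the family $\alpha_t$ by finitely many homotopies $\alpha_{t,s}$. Each is compactly supported in a ball $V$ and has $\alpha_{0,s}=\alpha_0$.

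Starting from $N_t=N$, we proceed by induction over these homotopies. Suppose that $N_t\subseteq U_0$ is contact for $\alpha_{t,0}$. The normal bundle of $\bigcup_t(N_t\cap V)\times\{t\}$ is trivial, since its Euler class is the restriction of a class in $H^2(V\times\La)=0$. Multiplying $\alpha_{t,s}$ by $e^{h_t}$, with $h_t|_{N_t}=0$, changes the normal component of the Reeb field of $\alpha_{t,0}$ by an arbitrary normal field. So we may assume that this Reeb field is nowhere tangent to $N_t$ in a neighborhood of the support of the homotopy.

Apply (H2) to the Reeb fields of $\alpha_{t,s}$. The resulting family satisfies the hypotheses of Proposition \ref{prop:holes} in $U_0$, with parameter space $\La\times[0,1]$. Apply that proposition and replace each $H_\tau$ by $F_\tau$. This gives contact submanifolds $N'_{t,s}\subseteq(U_0,\ker\alpha_{t,s})$ with $N'_{0,0}=N_0\#k'K_0$. Since $\ker\alpha_{0,s}=\xi_0$ for all $s$, we have $N'_{0,1}\simeq N'_{0,0}$. The induction continues with $N'_{t,1}$.
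\end{proof}

\section{Application to loose embeddings}\label{sec:iso}

The results of the introduction follow from an isocontact version of Proposition \ref{prop:family}.

\begin{theorem}\label{thm:family}
There is a formally trivial isocontact long knot $L$, depending only on $n$, with the following property. In the setting of Proposition \ref{prop:family}, let $i:N\to U$ be the inclusion. For all large $k$ there is a smooth family of isocontact embeddings $g_t:(N,\xi_0|_N)\to(U,\xi_t)$, $t\in\La$, with $g_0\simeq i\#kL$.
\end{theorem}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:par} and \ref{thm:whitney}}

We begin with the usual passage from formal embeddings to contact structures on a tubular neighborhood, as in \cite{CaPr,EM}. Let $f_t$, $t\in D^m$, be formal isocontact embeddings, genuine for $t\in\dd D^m$. Since $D^m$ is contractible, their formal symplectic normal bundles can be identified with one bundle over $N$. A neighborhood $U$ of its zero section $i:N\to U$ has a contact structure $\zeta$ that induces $\xi_N$ and this normal bundle.

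The isocontact monomorphisms extend to isomorphisms $TU|_N\to f_t^*TM$ that preserve the almost contact structures. By homotopy lifting, the given homotopies of monomorphisms extend to homotopies of isomorphisms, constant for $t\in\dd D^m$. The smooth and contact neighborhood theorems then extend $f_t$ to formal isocontact embeddings $\hat f_t:(U,\zeta)\to M$, genuine for $t\in\dd D^m$. By (H1), after shrinking $U$, their formal data are represented by contact structures $\xi_{t,s}$ on $U$ with
$$\xi_{t,0}=\zeta,\qquad\xi_{t,1}=\hat f_t^*\xi,\qquad\xi_{t,s}=\zeta\ \text{ for }t\in\dd D^m.$$
A path of almost contact structures is induced by a path of automorphisms of $TU$, uniquely up to homotopy. Thus each $\hat f_t:(U,\xi_{t,s})\to M$ is a formal isocontact embedding, and it is genuine if $s=1$ or $t\in\dd D^m$.

Theorem \ref{thm:family}, with $\La=D^m\times[0,1]$, gives isocontact embeddings $g_{t,s}:N\to(U,\xi_{t,s})$ with $g_{0,0}\simeq i\#kL$. Concatenating the homotopies $\hat f_t\circ g_{st,0}$ and $\hat f_t\circ g_{t,s}$, $s\in[0,1]$, we obtain:
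\begin{itemize}
\item[$(*)$] For all large $k$, the family $\hat f_t\circ(i\#kL)$ is homotopic to a genuine family, through formal families that are genuine over $\dd D^m$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $m=1$, $(*)$ says that formally isotopic isocontact embeddings satisfy $f_0\#kL\simeq f_1\#kL$ for some $k$. Apply this to $\iota$ and $L$, viewed as embeddings of a large disk in a large ball. We find $k_0$ with $k_0L\simeq(k_0+1)L$. Define $\LL=k_0L$. Then $kL\simeq\LL$ for every $k\geq k_0$, and the first claim follows.

Since $\LL$ is formally trivial, $f\#\LL$ is formally isotopic to $f$. Hence formally isotopic loose embeddings are isotopic. By (H5), every formal class contains a loose embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:par}]
Replace $\LL$ by $\iota$ in the given Darboux ball, and apply the construction above to the resulting family. We may take $\hat f_t$ genuine and independent of $t$ near one point of $N$ that maps into the ball. Insert $kL\simeq\LL$ near that point. The family $\hat f_t\circ(i\#kL)$ then differs from the original one by a $t$-independent contact isotopy inside the ball. So $(*)$ holds for the original family. Absorbing the genuine boundary homotopy into a collar of $\dd D^m$ makes the homotopy relative to $\dd D^m$.
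\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whitney}]
Transport the formal structure of $f$ along the smooth isotopy. Theorem \ref{thm:main}, applied in $M\setminus A$, gives a loose embedding $f'$ in $M\setminus A$ that is formally isotopic to $f$ in $M$. Applied in $M$, it gives $f'\simeq f$. The last assertion of the theorem is proved at the end of Subsection \ref{ssec:prooffamily}.
\end{proof}

\subsection{Intuition for Theorem \ref{thm:family}}

The filling $F$ is overtwisted, so Proposition \ref{prop:family} changes the contact structure of $N$. A moving contact submanifold carries a thin neighborhood along with it, and we look for a copy of the original $N$ in that neighborhood. Similar passages from overtwisted to prescribed structures appear in \cite{La,PP}. Here the neighborhood depends on the family, while $L$ must not. We therefore need one standard disk that fits, up to isotopy, in every neighborhood of the overtwisted one. We obtain it by ambient surgery, in the spirit of \cite{Av,CaEt}, along loose Legendrian disks, which can be pushed into any neighborhood.

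\subsection{Proof of Theorem \ref{thm:family}}\label{ssec:prooffamily}

Say that a closed set $X\subseteq\R^{2n+1}$ \emph{squeezes onto} a closed set $X'$ if contact isotopies supported in one fixed ball move $X$ into every neighborhood of $X'$. This relation is transitive.

\begin{proposition}\label{prop:squeeze}
There are an unknotted long knot $K_-$ and a formally trivial isocontact long knot $L$ whose image squeezes onto $K=K_0\#K_-$.
\end{proposition}

Assume this for the moment. Take the family $N_t$ of Proposition \ref{prop:family}. Since $\La$ is contractible, we can insert small long knots in all the $N_t$ at once. So for every large $k$ we can arrange $N_0\simeq N\#kK$. Gray stability and the neighborhood theorem give a neighborhood $V$ of $N_0$ and contact embeddings $G_t:(V,\xi_0)\to(U,\xi_t)$, equal to the inclusion for $t=0$ and near $\dd N$. By Proposition \ref{prop:squeeze}, there is an isocontact embedding $g\simeq i\#kL$ with image in $V$. The family $g_t=G_t\circ g$ proves Theorem \ref{thm:family}.\hfill$\Box$

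\smallskip
We can now finish the proof of Theorem \ref{thm:whitney}. Since $K$ is unknotted, the standard disk in a large ball can be smoothly disjoined from the complement of any open neighborhood of $K$. If this were always possible by a contact isotopy, Proposition \ref{prop:squeeze} would hold with $L=\iota$. The arguments above would then make all formally isotopic isocontact embeddings isotopic. This contradicts \cite[Theorem 1.1]{CaEt}, which gives formally isotopic, non-isotopic isocontact embeddings of codimension two in the standard $S^{2n+1}$.

\smallskip
It remains to prove Proposition \ref{prop:squeeze}. We start with a model.

\begin{lemma}\label{lem:model}
There are an unknotted long knot $K_-$ with overtwisted induced structure, a union $\Delta$ of two disjoint Legendrian disks with $\Delta\cap K_-=\dd\Delta$, and a smooth family of unknotted long knots $X_\e$, $\e\in(0,1]$, such that:
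\begin{itemize}
\item[-] the induced structure of $X_\e$ is standard relative to infinity;
\item[-] $X_\e$ equals $K_-$ off a fixed ball, and lies in any given neighborhood of $K_-\cup\Delta$ for small $\e$.
\end{itemize}
\end{lemma}

\begin{proof}
The boundary of $D^*S^{n-1}\times D^2$ is the open book $\ob(T^*S^{n-1},\mathrm{id})$. Attach a Weinstein $n$-handle along the zero section $S$ of a page. This cancels the $(n-1)$-handle and gives the standard ball up to Weinstein homotopy \cite{CE}. Its boundary is $\ob(T^*S^{n-1},\tau_S)$, where $\tau_S$ is the Dehn twist. By Moser's argument we may take this ball to be the unit ball of $\C^n$ with Liouville form $\lambda+dh$, where $\lambda$ is radial and $h$ is supported in the interior. Let $C$ be the cocore of the $n$-handle.

In $(\C^n\times\R,dz+\lambda)$, consider the graphs of $h-z_0$ and $h\circ\rho^{-1}+z_0$ over the unit ball, where $z_0>\max|h|$ and $\rho$ is a Hopf rotation. Join them by a $U(n)$-invariant rim to form a sphere $\Sigma^{2n}$. The orbits in the rim, including the equator $X$, are standard contact spheres transverse to the characteristic foliation. The holonomy between them is equivariant, hence a Hopf rotation. Extend the cocores $C$ and $\rho(C)$ of the two graphs along the foliation to disks $C_1$ and $C_2$ with boundary on $X$. Choose $\rho$ so that $\dd C_2$ is a small Reeb push-off of $\dd C_1$.

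From the lower hemisphere remove a thin handle neighborhood of $C_1$, and add one of $C_2$. We obtain a domain $\Sigma'\subseteq\Sigma$ whose boundary $K_-$ is transverse to the foliation, and hence contact. Removing the first handle recovers $D^*S^{n-1}\times D^2$. In its boundary, the push-off $\dd C_2$ of the belt sphere is Legendrian isotopic to the attaching sphere $S$. This has two consequences. First, the second handle smoothly cancels the $(n-1)$-handle, so $\Sigma'$ is a ball and $K_-$ is unknotted. Second, $K_-$ is the contact $(+1)$-surgery on $S$, that is, $\ob(T^*S^{n-1},\tau_S^{-1})$. This is overtwisted, classically for $n=2$ and by \cite{CMP} in general.

The region of $\Sigma$ between $K_-$ and $X$ consists of two Weinstein handles attached to $K_-$. The contact form vanishes on their cores, whose union is $\Delta$. Making the handles thinner isotopes $X$, through transversals $X_\e$ to the foliation, into any neighborhood of $K_-\cup\Delta$. Finally, regard $\R^{2n+1}$ as a subset of $S^{2n+1}$. Apply a contact isotopy that makes $K_-$ agree with a linear $S^{2n-1}$ near a point away from the handles, and remove that point.
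\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squeeze}]
By Lemma \ref{lem:fill} and (H3), the induced structures on $K_-$ and $K=K_0\#K_-$ are isomorphic relative to infinity. Both normal bundles are trivial relative to infinity, since $H^2(S^{2n-1})=0$. Hence there is a contactomorphism $\Psi:(V_-,K_-)\to(V,K)$ of tubular neighborhoods that is the identity near infinity. As $K_-$ is unknotted, radial compression moves any compact set into $V_-$. It can be taken to be a smooth isotopy that fixes any given smaller tubular neighborhood.

Compress $\Delta$ in this way and apply (H4) in $V_-\setminus K_-$. We get loose Legendrian disks $\Delta'\subseteq V_-$ that agree with $\Delta$ near $K_-$ and are formally isotopic to $\Delta$ in the complement of $K_-$. The Legendrian neighborhood theorem gives a contactomorphism
$$\Theta:\Op(K_-\cup\Delta)\longrightarrow\Op(K_-\cup\Delta')$$
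that is the identity near $K_-$. The formal isotopy identifies the normal bundles of the disks compatibly with $\Theta$, so $\Theta$ is smoothly isotopic to the inclusion. Thus, for small $\e$, the long knot $\Theta(X_\e)\subseteq V_-$ is unknotted. Compressing an isotopy from it to $K_-$, we see that the two are smoothly isotopic within $V_-$. Consequently $L_1=\Psi\Theta(X_\e)$ is smoothly isotopic to $K$. So $L_1$ is unknotted, and its induced structure is standard.

Letting $\e\to0$ shows that $L_1$ squeezes onto $K\cup\Psi(\Delta')$. Given any neighborhood of $K$, compress $\Psi(\Delta')$ smoothly into it, relative to $\Op(K)$. The existence part of (H4) gives loose Legendrian disks there in the same formal class. By the uniqueness part, a contact isotopy carries $\Psi(\Delta')$ to these disks. It is compactly supported in the complement of $K$ in a fixed ball. Hence $K\cup\Psi(\Delta')$ squeezes onto $K$, and so does $L_1$.

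We still have to correct the formal class. Choose a smooth isotopy from $\iota$ to an embedding with image $L_1$, and transport the formal structure of $\iota$ along it. The knot $L_1$ has a neighborhood contactomorphic to a standard tube $\R^{2n-1}\times D^2(r)$. Applying (H5) in this tube gives a formally trivial isocontact long knot $L$ inside it. The contact dilation of the tube shrinks the knotted part of $L$ to a point of $L_1$. So $L$ squeezes onto $L_1$, and therefore onto $K$.
\end{proof}

\end{document}
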